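\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\TT{\mathbb T}
\def\eps{\varepsilon}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cP{\mathcal P}
\def\cQ{\mathcal Q}
\def\qq{\mathsf q}
\def\pp{\mathsf p}
\def\ur{\underline\rho}
\def\la{\lessapprox}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Euler flows from rest with vorticity in $L^{4/3,\infty}$]{Euler flows from rest with vorticity in the space-time Lorentz space $L^{4/3,\infty}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
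Bru\`e and Colombo constructed a finite energy solution of the two dimensional Euler equations which leaves the state of rest and has vorticity in $C^0_tL^{1,\infty}_x$. For every $p<4/3$ we construct such a solution whose vorticity belongs to $C^0_tL^p_x$ and also to the endpoint spaces $L^{4/3,\infty}_{t,x}$ and $L^{4/3,\infty}_tL^{4/3}_x$. More generally, any two smooth states can be joined in this class.
\end{abstract}

\maketitle

\section{Introduction}

We study the Euler equations on $\TT^2=\RR^2/\mathbb Z^2$,
\begin{equation}\label{EU}
\partial_t u+\dv(u\otimes u)+\nabla \mathrm p=0,\qquad \dv u=0 .
\end{equation}
For regular solutions the vorticity $\omega=\curl u$ is transported:
\begin{equation}\label{VOR}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Solutions with bounded vorticity are unique \cite{Yud}. Uniqueness is now known to fail for vorticity in $L^p$, for every finite $p$ \cite{Choi,Coi,HQSZ}. In those examples the vorticity is still rearranged by the flow. A stronger failure occurs when a fluid at rest starts to move, since both energy and vorticity must then be created. How integrable can the vorticity of such a solution be?

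Bru\`e and Colombo \cite{BC} gave an example with $u\in C^0_tL^2_x$ and $\omega\in C^0_tL^{1,\infty}_x$. We reach every exponent below $4/3$ uniformly in time, and the exponent $4/3$ itself in two Lorentz spaces.

\begin{theorem}\label{main}
Let $1<p<4/3$, and let $u_0,u_1$ be smooth divergence free fields on $\TT^2$ with zero mean. There is a weak solution $u\in C^0([0,1];L^2(\TT^2))$ of \eqref{EU} with $u(0)=u_0$ and $u(1)=u_1$ such that
\begin{itemize}
\item[(i)] $\omega\in C^0([0,1];L^p(\TT^2))$;
\item[(ii)] $\omega\in L^{4/3,\infty}([0,1]\times\TT^2)$ and $\omega\in L^{4/3,\infty}([0,1];L^{4/3}(\TT^2))$, that is,
\[
\big|\{(t,x):|\omega(t,x)|>\lambda\}\big|+\big|\{t:\|\omega(t)\|_{L^{4/3}}>\lambda\}\big|\le C\lambda^{-4/3}\quad\text{for all }\lambda>0;
\]
\item[(iii)] $\omega$ is locally Lipschitz outside a closed set of times of measure zero.
\end{itemize}
\end{theorem}

The case $u_0=0\ne u_1$ contains the theorem of \cite{BC}. By varying $u_1$, every smooth datum has infinitely many solutions in this class.

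After \cite{BC}, Buck and Modena \cite{BM} treated Hardy spaces with exponent below one. The closest earlier result is due to Bru\`e, Colombo and Kumar \cite{BCK}, who obtained solutions from rest with $\omega\in C^0_tL^p_x$ for $p\le 1+1/6500$. Their scheme has since been applied to vortex sheet data \cite{DW,Li}. Cheskidov and Luo \cite{CL} obtained $\omega\in L^1_tL^q_x$ for any $q<\infty$, without a uniform energy bound.

In the opposite direction, energy is conserved if $\omega\in L^\infty_tL^{3/2}_x$ \cite{CLNS}. Such solutions are renormalized \cite{CS}, and Huysmans \cite{Huy} proved this for all solutions of \eqref{VOR} in $L^{3/2}_{t,x}$.

\subsection{Strategy of proof}
We work with exact solutions of \eqref{VOR} interrupted by finitely many jumps. At each step of the iteration, every jump is replaced by a short evolution with many smaller jumps. Momentum is carried by Lamb--Chaplygin dipoles of variable radius, a building block introduced in \cite{BCK}.

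The following heuristic explains the exponent. A dipole with impulse $\eps$ and radius $\ell$ has vorticity $\eps\ell^{-3}$ and speed $\eps\ell^{-2}$. On a trip of length $r$ it contributes $\eps^{q-1}\ell^{4-3q}r$ to $\iint|\omega|^q$. For $q=4/3$ this is the \emph{cost} $\eps^{1/3}r$, whatever the radius. To distribute vorticity of size one in a square of side $r$ among its subsquares, one needs $\eps\sim r^3$. The cost is then the area of the square. Hence all generations of subsquares have the same total cost, which is the behaviour of a function in $L^{4/3,\infty}$.

To prove (ii) we cannot lose even a constant factor per generation. We therefore use two kinds of jumps. \emph{Cell jumps} carry the part of the vorticity which fills area, and are subdivided with a summable loss. All other errors are \emph{remainders}, whose cost is smaller by a power. Two further points are needed.
\begin{itemize}
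\item Our dipoles have a small net circulation. They travel on circles, as in the classical solutions described in \cite{MvH}, and move circulation between isolated points.
\item Every operation disturbs the distant fluid through its quadrupole field, and repairing this directly would cost too much. We arrange that the quadrupole moment has zero time average.
\end{itemize}

Treating subsquares one at a time is an idea from the work \cite{BCK2} on the transport equation. The gluing of exact solutions comes from \cite{Isett}. Cancellations in time average are used in \cite{CL,GR,BCK}, and pointwise weights in \cite{Dai}.

\begin{remark}
The endpoint bounds in (ii) are integrated in time. We do not obtain the stronger bound $\omega\in L^\infty_tL^{4/3,\infty}_x$, and we prove no uniqueness theorem at the exponent $4/3$.
\end{remark}

\section{Iteration and Euler flows with jumps}

\subsection{Notation}
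Let $u_f=K*f$, where $K$ is the Biot--Savart kernel of $\TT^2$. Let $S_t$ be the solution operator of \eqref{VOR} on Lipschitz vorticities \cite{MB}. We write $\odot$ for the symmetrized tensor product and $\cD=\curl\dv$. The adjoint of $\cD$ on symmetric tensors is $\cE\phi=\operatorname{sym}\nabla\nabla^\perp\phi$, and
\begin{equation}\label{bil}
u_f\cdot\nabla g+u_g\cdot\nabla f=2\cD(u_f\odot u_g).
\end{equation}
On a disc, the kernel of $\cE$ is $\cP=\operatorname{span}\{1,x_1,x_2,|x|^2\}$. The \emph{moments} of a distribution supported in a disc are its restriction to $\cP$. The distribution is \emph{balanced} if they vanish. Fix a radial $\varphi\in C_c^\infty(B_1)$ with $\int\varphi=1$ and $\int|x|^2\varphi=0$, and set $\varphi_s=s^{-2}\varphi(\cdot/s)$.

Choose $\sigma\in(0,1/100)$ so that $b:=\frac32+2\sigma$ satisfies $p<2/b$. Set
\[
\kappa=\frac\sigma{1000},\qquad \xi=\frac{\sigma\kappa}{10},\qquad \eta=\frac\xi{100},\qquad \beta=\frac{b-1}{3-b}-\xi\ \ge\ \frac13+\sigma .
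\]
To a \emph{level} $\eps\le\eps_0$ we associate
\[
L=\eps^{-\delta},\qquad h=\eps^\kappa,\qquad \ell_\eps=\eps^{1/(3-b)} .
\]
Constants in $\lesssim$ and $\approx$ may depend on $\sigma$, $\delta$ and a large integer $M$. We write $X\la Y$ if $X\lesssim L^NY$ for a numerical constant $N$. We choose $\delta>0$ so that $N\delta\le\eta/10$ for the finitely many such $N$ which occur. Then we choose $M$ large, and finally $\eps_0$ small.

A \emph{weight} is a $1$-Lipschitz function $\rho:\TT^2\to[\eps,\frac1{10}]$ with $\int\rho^{-2}\le AL$. Its minimum is $\ur$. A function $\omega$ is \emph{tame} if
\[
|\omega|+\rho|\nabla\omega|\le AL\rho^{-b}.
\]
In Definition \ref{jump} we take $A=1$. Inside proofs, $A$ is a numerical constant which may increase finitely many times. We require $M^\delta\ge A$, so that $A=1$ is restored at every level below $\eps/M$. If $s\ge\eps$, then $\min\{\rho,s+|\cdot-x|\}$ is again a weight, and tame functions remain tame for it.

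A \emph{frame} is a triple $(\rho,x_0,r)$ with $\rho(x_0)\le r\le\frac1{10}$. Given a frame, put
\[
d=r+|\cdot-x_0|\ge\rho,\qquad w=(r/d)^3,
\]
\[
[g]_w=\sup\Big\{\int g\phi:\ \phi\in C^\infty(\TT^2),\ |\cE\phi|\le\frac1{w\rho}\Big\},\qquad \|g\|_w=\sup\frac{\rho^3|g|}{w}+[g]_w .
\]
For $\alpha\in\{\frac13,\beta\}$ let
\[
\Psi_\alpha(\eps,r)=\eps r\,\min\{\eps,r^{3/2-\sigma}\}^{\alpha-1}.
\]
This is the maximum of $\eps^\alpha r$ and $\eps r^{\alpha'}$, for some $\alpha'\in[\frac{2\sigma}3,1]$. Hence, for $x,y\in(0,1]$,
\begin{equation}\label{Psi}
\Psi_\alp<span></span>ha(x\eps,yr)\le\max\{x^{1/3}y,\;xy^{2\sigma/3}\}\,\Psi_\alpha(\eps,r),\qquad \Psi_\alpha(y^3\eps,r/y)\le\Psi_\alpha(\eps,r).
\end{equation}

\subsection{Admissible jumps}
Let $Q$ be the square of side $r/10$ centered at $x_0$. The evaluations at the four points $a_j\in\{x_0,\,x_0\pm\frac r{40}e_1,\,x_0+\frac r{40}e_2\}$ form a basis of $\cP^*$. So, for $f$ supported in $Q$, there is a unique function
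\[
\Pi f=\sum_{j=1}^4\gamma_j\varphi_{hr}(\cdot-a_j)
\]
with the moments of $f$, and $|\gamma_j|\lesssim\|f\|_{L^1}$.

\begin{definition}\label{jump}
An \emph{admissible jump} of level $\eps$ consists of a frame and two tame functions $\omega^\pm$ with zero mean, such that $g=\omega^+-\omega^-$ is of one of the following types.
\begin{itemize}
\item \emph{Cell jump}: $\rho(x_0)=r$, $\eps\le r^{3/2-\sigma}$, and $g=f-\Pi f$ with $f$ supported in $Q$ and $|f|\le\eps r^{-3}$. Its cost is $\Phi=\eps^{1/3}r$ and its duration is $T=\eps^\beta r$.
\item \emph{Remainder}: $\|g\|_w\le\eps^{1-\eta}$. Its cost is $\Phi=\eps^{-3\eta}\Psi_{1/3}(\eps,r)$ and its duration is $T=\eps^{-3\eta}\Psi_\beta(\eps,r)$.
\end{itemize}
In both cases we require
\begin{equation}\label{adm}
T\le\eps^\eta\ur^{\,b}.
\end{equation}
\end{definition}

Since $T\ge\eps^\beta\ur$ and $\eps^\beta=\eps^{-\xi}\ell_\eps^{b-1}$, every admissible jump satisfies
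\begin{equation}\label{cons}
\ell_\eps\le\eps^{3\xi/2}\ur,\qquad \eps\le\eps^{\xi}\ur^{\,3-b},\qquad T\le\eps^{\beta-1/3}\Phi=\eps^{-\xi}\ell_\eps^{4b/3-2}\Phi .
\end{equation}

A \emph{broken solution} is a right continuous path which evolves by $S_t$ except at finitely many jumps. If an admissible jump occurs at time $t$, its \emph{window} is $[t,t+T)$. A broken solution is \emph{admissible} if all its jumps are admissible and their windows are disjoint and contained in the time interval.

\begin{propos}\label{iter}
For every admissible jump there is an admissible broken solution $\omega$ on $[0,T]$, with $\omega(0)=\omega^-$ and $\omega(T)=S_T\omega^+$, such that
\begin{itemize}
\item[(i)] its jumps have level at most $\eps/2$ and total cost at most $(1+\eps^\eta)\Phi$;
\item[(ii)] for some $\Theta:[0,T]\to[0,1]$ and all $q\in[1,\infty]$,
\begin{equation}\label{Lq}
\|\omega(t)-S_t\omega^+\|_{L^q}\lesssim\Theta(t)\,\ell_\eps^{2/q-b},\qquad \int_0^T\Theta\,dt\lesssim\ell_\eps^{4b/3-2}\Phi .
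\end{equation}
\end{itemize}
\end{propos}

\begin{proof}[Proof of Theorem \ref{main} given Proposition \ref{iter}]
Take a smooth path $\Omega_1(t)$ of vorticities with zero mean, with $\Omega_1(0)=\curl u_0$ and $\Omega_1(t)=S_{t-1}\curl u_1$ for $t\ge\frac12$. By time scaling, it suffices to join the endpoints of $\Omega(t)=\Lambda^{-1}\Omega_1(t/\Lambda)$ on $[0,\Lambda]$. This path solves \eqref{VOR} up to an error $O(\Lambda^{-2})$ with zero mean.

Let $\rho\equiv r=\frac1{10}$, and let $\Lambda/2$ be a large multiple of $\eps_0^\eta r^b$. Divide $[0,\Lambda/2]$ into intervals of this length, and apply Lemma \ref{glue} below on each of them, with $\qq=0$ and $J=\eps_0$. We obtain an admissible broken solution $\omega_0$ joining $\Omega(0)$ to $\Omega(\Lambda)$, whose jumps are remainders of level $\eps_0$.

We pass from $\omega_j$ to $\omega_{j+1}$ by applying Proposition \ref{iter} in every window. The jumps form a tree with nested windows, and those of $\omega_j$ have level at most $\eps_j=2^{-j}\eps_0$. Since $\prod_j(1+\eps_j^\eta)<\infty$, part (i) gives
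\begin{equation}\label{anti}
\sum_{\mathcal N}\Phi\le C
\end{equation}
for every family $\mathcal N$ of jumps none of which descends from another.

Since $2/p>b$, \eqref{Lq} shows that $\omega_j$ converges uniformly in $L^p$ to some $\omega$. The same estimate at $t=0$ shows that the jumps of $\omega_j$ tend to zero uniformly in $L^p$. Thus $\omega\in C^0_tL^p_x$, it has the required endpoints, and the velocities converge uniformly in $L^2$.

Each jump satisfies $|\int g\phi|\lesssim\eps^{1-\eta}r\|\phi\|_{C^2}\le\eps^{1/2}\Phi\|\phi\|_{C^2}$. For a remainder this follows from $w\rho\le r$. For a cell jump it holds because $g$ is balanced and $\|g\|_{L^1}\lesssim\eps/r$. By \eqref{anti} the limit solves $\partial_t\omega+\cD(u_\omega\otimes u_\omega)=0$. As $u_\omega$ has zero mean, this is \eqref{EU}. By \eqref{cons} and \eqref{anti}, the windows of $\omega_j$ have total length at most $C\eps_j^\sigma$, which proves (iii).

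Finally, consider the jumps with level in $(2^{-k-1},2^{-k}]$. None descends from another, so their windows are disjoint. Let $\Delta_k$ be the sum of the modifications made in these windows, so that $\omega=\omega_0+\sum_k\Delta_k$. With $\ell_k=2^{-k/(3-b)}$, estimates \eqref{Lq} and \eqref{anti} give
\[
\|\Delta_k\|_{L^\infty_tL^q_x}\le C\ell_k^{2/q-b},\qquad \|\Delta_k\|_{L^1_tL^q_x}\le C\ell_k^{2/q+b/3-2}.
\]
Take either $F_k(t,x)=|\Delta_k|$ and $\lambda_k=\ell_k^{-b}$, or $F_k(t)=\|\Delta_k(t)\|_{L^{4/3}}$ and $\lambda_k=\ell_k^{3/2-b}$. In both cases $\lambda_k$ grows geometrically, $F_k\le C\lambda_k$, and $\int F_k\le C\lambda_k^{-1/3}$. The terms with $\lambda_k\le\lambda$ have sum at most $C\lambda$, and the others have total integral at most $C\lambda^{-1/3}$. Chebyshev's inequality proves (ii).
\end{proof}

It remains to prove Proposition \ref{iter}. Section \ref{prel} provides tools for gluing and splitting jumps, and Section \ref{build} constructs the dipole flights. The new solution is defined in Section \ref{pert}, and its jumps are estimated in Section \ref{err}.

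\section{Preliminary lemmas}\label{prel}
In this section a level and a frame are fixed.

\subsection{Balanced functions}
\begin{lemma}\label{korn}
Let $B$ be a disc of radius $s\le\frac15$ and let $w_B=\min_Bw$. If $|\cE\phi|\le(w\rho)^{-1}$, there is $P\in\cP$ with
\[
s^{-1}|\phi-P|+|\nabla(\phi-P)|\la w_B^{-1}\quad\text{on }B.
\]
Consequently, if $f$ and $Y$ are supported in $B$ and $f+\dv Y$ is balanced, then
\[
[f+\dv Y]_w\la w_B^{-1}\big(s\|f\|_{L^1}+\|Y\|_{L^1}\big).
\]
\end{lemma}
\begin{proof}
The infinitesimal rigid motions are the fields $\nabla^\perp P$ with $P\in\cP$. Apply Korn's inequality in $L^{2+\delta}(B)$ to $\nabla^\perp\phi$, and then Morrey's inequality. The claim follows because $\int\rho^{-2-\delta}\le AL^2$.
\end{proof}

\begin{lemma}\label{atoms}
Let $g$ be Lipschitz with $\|g\|_w\le J\le\ur^{\,3-b}$. Then $g$ is a sum of $\lesssim L$ balanced functions $g_i$, supported in discs $B(x_i,\rho_i/100)$ with $\rho_i=\rho(x_i)$, and $|g_i|\lesssim Jw(x_i)\rho_i^{-3}$. If $g$ is tame, so is $\sum c_ig_i$ for all $c_i\in[0,1]$.
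\end{lemma}
\begin{proof}
Take a Whitney cover by $\lesssim\int\rho^{-2}$ discs $B_i=B(x_i,\rho_i/1000)$ with bounded overlap. Let $\chi_i$ be a subordinate partition of unity with $|\nabla^k\chi_i|\lesssim\rho_i^{-k}$. By the Hahn--Banach theorem, $g=\cD\Sigma$ for a measure $\Sigma$ with $\int(w\rho)^{-1}d|\Sigma|\le J$. Set
\[
F_i=\cD(\chi_i\Sigma)-\chi_ig,\qquad F_{ij}=\chi_jF_i-\chi_iF_j .
\]
Since $\sum_iF_i=0$, we have $\sum_jF_{ij}=F_i$. Moreover $|\langle F_{ij},P\rangle|\lesssim Jw(x_i)\rho_i^{-1}\sup_{B_i}|P|$ for $P\in\cP$.

For intersecting discs, choose smooth functions $G_{ij}=-G_{ji}$ supported in $B_i\cup B_j$, with the moments of $F_{ij}$ and with $|\nabla^kG_{ij}|\lesssim Jw(x_i)\rho_i^{-3-k}$. The functions $g_i=\chi_ig+\sum_jG_{ij}$ sum to $g$. Each has the moments of $\cD(\chi_i\Sigma)$, which vanish. The stated bounds follow from the bounded overlap.
\end{proof}

\subsection{Velocity estimates}
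Let $\chi$ be a fixed cutoff around $x_0$, equal to one on $B(x_0,\frac15)$. Identifying $\RR^2$ with $\mathbb C$, define the quadrupole moment
\[
\cQ g=\int g\,\chi\,(x-x_0)^2\,dx\in\RR^2 .
\]
By rescaling fixed profiles, choose balanced functions $\psi_1,\psi_2$ supported in $B(x_0,r/3)$, with $\cQ\psi_j=e_j$ and $|\nabla^k\psi_j|\lesssim r^{-4-k}$. Put $V_j=u_{\psi_j}$. For $\lambda\in\RR^2$ we write $\lambda\psi=\sum\lambda_j\psi_j$ and $\lambda V=\sum\lambda_jV_j$. Then $\|\psi_j\|_w\la r^{-1}$ and $|\nabla^kV|\lesssim d^{-3-k}$.

A quadrupole field acting on a tame function produces errors which decay only like
\[
\tilde w=w\max\{1,\rho/r\}^{2-b}\le1 .
\]
We define $[\cdot]_{\tilde w}$ and $\|\cdot\|_{\tilde w}$ as before. From $\rho\le d$ we get
\begin{equation}\label{elem}
\begin{gathered}
\tilde w\rho d\le r^2,\qquad d^{-3}\le r^{-1-b}\tilde w\rho^{b-2},\\
\tilde w\rho^{-2}\le\ur^{-b}w\rho^{b-2},\qquad r^2d^{-4}\le r^{-b}w\rho^{b-2}.
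\end{gathered}
\end{equation}
Since $[\cD\Sigma]_w\le\int|\Sigma|/(w\rho)$, we also have
\begin{align}
[\cD(y\odot u)]_w&\la1&&\text{if }|y|\le w\rho^{b-2}\text{ and }|u|\le\rho^{1-b},\label{W1}\\
[\cD(V_j\odot z)]_w&\la r^{-1-b}&&\text{if }|z|\le r^{2-b}\rho^{-1}.\label{W2}
\end{align}
The bound \eqref{W1} also holds with $\tilde w$ in place of $w$.

\begin{lemma}\label{vel}
If $\omega$ is tame, then $|u_\omega|+\rho|\nabla u_\omega|\la\rho^{1-b}$ and $|K*(u_\omega\cdot\nabla\omega)|\la\rho^{1-2b}$. For any $g$,
\[
|\cQ g|\lesssim r[g]_{\tilde w},\qquad |u_g|\la\|g\|_{\tilde w}\,\rho^{-2},\qquad |u_g-(\cQ g)V|\la\|g\|_{\tilde w}\,\ur^{-b}w\rho^{b-2}.
\]
\end{lemma}
\begin{proof}
Fix $x$. Split $K(x-\cdot)$ into a part supported in $B(x,\rho(x)/2)$ and a smooth part $\phi$ with $|\nabla^k\phi(y)|\lesssim\varrho^{-1-k}$, where
\[
\varrho=|x-y|+\rho(x)\ge\max\{\rho(x),\rho(y)\}.
\]
The first part is always controlled by the pointwise bounds. For tame $\omega$, the second part contributes at most
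\[
\int\rho(y)^{-2}\varrho^{2-b}\varrho^{-1-k}\,dy\la\rho(x)^{1-b-k}
\]
to $\nabla^ku_\omega(x)$, for $k=0,1$ and up to a factor $CL$. The second claim follows in the same way from $u_\omega\cdot\nabla\omega=\cD(u_\omega\otimes u_\omega)$.

Now let $\|g\|_{\tilde w}=1$. The bound on $\cQ g$ follows from $\tilde w\rho\le r$. The two parts of the kernel give
\[
|u_g(x)|\lesssim(\tilde w\rho^{-2})(x)+\sup_y\big(\tilde w\rho|\cE\phi|\big)(y).
\]
Points with $d(y)\ge d(x)/4$ contribute $\lesssim(\tilde w\rho^{-2})(x)$. The other points contribute $\lesssim r\,d(x)^{-3}$. This proves the bound on $u_g$.

If $\cQ g=0$ and $d(x)\ge4r$, we may subtract from $\phi$ the product of $\chi$ and a harmonic quadratic with coefficients $O(d(x)^{-3})$, so that $\cE\phi(x_0)=0$. Then $|\cE\phi(y)|\lesssim d(y)d(x)^{-4}$ for $d(y)\le d(x)/4$. By the first inequality in \eqref{elem}, these points and the subtracted term contribute $\lesssim r^2d(x)^{-4}$. Hence $|u_g|\lesssim\tilde w\rho^{-2}+r^2d^{-4}$ whenever $\cQ g=0$. Apply this to $g-(\cQ g)\psi$ and use \eqref{elem}.
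\end{proof}

In a time $t\le\eps^\eta\ur^{\,b}$, the flow of a tame solution moves points by $\la\eps^\eta\rho$ and has differential close to the identity. By a continuity argument, tame data therefore stay tame for such times.

\subsection{Gluing}
The next lemma removes the slowly decaying error by means of one additional jump.

\begin{lemma}\label{glue}
Let $T\le\eps^\eta\ur^{\,b}$ and $J\le\eps^\eta\ur^{\,3-b}$. Let $\Omega$ be Lipschitz on $[0,T]\times\TT^2$ and tame at all times. Suppose that, for a bounded function $\qq:[0,T]\to\RR^2$,
\[
F:=\partial_t\Omega+u_\Omega\cdot\nabla\Omega=\qq V\cdot\nabla\Omega+H=2\cD(\qq V\odot u_\Omega)+H',
\]
where
\[
\Big|\int_0^T\qq\Big|\la JrT,\qquad \int_0^T|\qq|\la Jr^{1+b},\qquad \sup_t\Big[\int_0^tH'\Big]_w\la J .
\]
Suppose also that $\int_0^T|H(t,X(t))|\,dt\la J(w\rho^{-3})(X(0))$ along almost every trajectory $X$ of $u_\Omega-\qq V$.

Let $\omega(t)=S_t\Omega(0)$. One can add a function $k$ to $\omega$ at time $T/2$, and continue by the Euler flow, so that both paths are tame and their difference $e=\Omega-\omega$ satisfies
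\[
\|k\|_w+\|e(T)\|_w+\sup_t\|e(t)\|_{\tilde w}\la J .
\]
If $F$ and $\qq$ vanish on $[T/2,T]$, one can modify $\Omega$ instead of $\omega$.
\end{lemma}

Thus two jumps of norm $\la J$ take either path to the other.

\begin{proof}
Let $e$ jump by $\lambda\psi$, where $|\lambda|\le r^{4-b}$. Both paths are then tame. Put
\[
N=\sup_t\|e\|_{\tilde w},\qquad \pp=\cQ e-\qq,\qquad y=u_e-(\cQ e)V .
\]
By Lemma \ref{vel},
\begin{equation}\label{py}
r^{-1-b}\int_0^T\big(|\pp|+|\cQ e|\big)\la J+\eps^\eta N,\qquad T|y|\la\eps^\eta Nw\rho^{b-2}.
\end{equation}

\emph{Step 1: a rough bound.}
The two transporting fields $u_\Omega-\qq V$ and $u_\omega$ differ by $\pp V+y$. Set $\vartheta=\eps^\eta w/\tilde w$. Then $T\rho^{-b}\le\vartheta$, and all trajectories move by $\la\vartheta\rho$. By Gronwall's lemma, \eqref{elem} and \eqref{py}, the two backward trajectories from a point $(t,x)$ stay within distance
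\begin{equation}\label{traj}
\la(J+\eps^\eta N)\,\tilde w\rho^{b-2}.
\end{equation}
The common initial datum is tame, so $|e|\la(J+|\lambda|/r+\eps^\eta N)\tilde w\rho^{-3}$.

Away from the jump,
\begin{equation}\label{et}
\partial_te=H'-2\cD(\pp V\odot u_\Omega)-\cD\big(y\odot(u_\Omega+u_\omega)\big)+\cD\big((\cQ e)V\odot u_e\big).
\end{equation}
By \eqref{elem}, \eqref{W1} and \eqref{py}, we get $[e(t)-1_{t\ge T/2}\lambda\psi]_{\tilde w}\la J+\eps^\eta N$. Absorbing the last term gives $N\la J+|\lambda|/r$.

\emph{Step 2: the choice of $\lambda$.}
Step 1 implies
\[
\Big|\lambda-\frac2T\int_0^T\pp\Big|\la Jr+\eps^\eta|\lambda| .
\]
The vector on the left depends continuously on $\lambda$. Brouwer's theorem gives $|\lambda|\la Jr$ with $\int_0^T\pp=0$. In particular $N\la J$ and $\|k\|_w\la J$.

\emph{Step 3: the final time.}
Compare again the backward trajectories from $(T,x)$, now at time zero. Along them $V=V(x)+O(\vartheta d^{-3})$, up to powers of $L$, and the term $\pp V(x)$ integrates to zero. The Lipschitz term in Gronwall's lemma is $\la T\rho^{-b}$ times \eqref{traj}. So the distance at time zero is
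\[
\la\vartheta J\tilde w\rho^{b-2}+Jw\rho^{b-2}\lesssim Jw\rho^{b-2},
\]
and $|e(T)|\la Jw\rho^{-3}$.

By Lemma \ref{vel},
\[
|u_e|+|u_\Omega(t)-u_\Omega(0)|\la J\rho^{-2}+T\rho^{1-2b}\lesssim r^{2-b}\rho^{-1}.
\]
In the time integral of \eqref{et} we may replace $\pp V\odot u_\Omega$ by $\pp V\odot(u_\Omega-u_\Omega(0))$. Now \eqref{W1}, \eqref{W2} and \eqref{py} give $[e(T)]_w\la J$.
\end{proof}

\subsection{Splitting a jump}
\begin{lemma}\label{split}
Let $\omega^\pm$ be tame, $T\le\eps^\eta\ur^{\,b}$, and $\omega^+-\omega^-=\sum_{i=1}^Ng_i$. Assume that each $g_i=f_i+k_i$ is balanced, where $f_i,k_i$ are Lipschitz and supported in $B(x_i,\rho_i/4)$, $\rho_i=\rho(x_i)$, and
\[
|f_i|+|k_i|+\rho_i|\nabla k_i|\le A_i .
\]
Assume that all the sums $\omega^-+\sum_{i\le j}f_i$ are tame. Let $\rho_*=\ur$. If $x_i=x_0$ for all $i$ and $\rho(x_0)=r$, one may take $\rho_*=r$ instead. Let $0<t_1<\dots<t_N\le T/4$, and suppose that
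\[
I:=\sum_i\frac{A_i\rho_i^3}{w(x_i)}\le\rho_*^{3-b},\qquad \frac{It_N}{\rho_*^{b}}+\frac1{rT}\Big|\sum_it_i\cQ g_i\Big|\la J\le\eps^\eta\ur^{\,3-b}.
\]
Then there is a tame broken solution $\omega$ from $\omega^-$ to $S_T\omega^+$, with jumps at the times $t_1,\dots,t_N,T/3,2T/3$, such that:
\begin{itemize}
\item[(i)] The $i$-th jump is $f_i\circ X_{t_i}^{-1}+\pi_i+k_i$, where $X$ is the flow of $u_\omega$. The sum of the first two terms has the moments of $f_i$. The function $\pi_i$ is supported in any prescribed subdisc of radius $\approx\rho_i$, and $|\pi_i|\la t_N\rho_i^{-b}\|f_i\|_{L^\infty}$.
\item[(ii)] The last two jumps have norm $\|\cdot\|_w\la J$.
\item[(iii)] $|\omega(t)-S_t\omega^+|\la J\rho^{-3}+\sum_iA_i1_{B(x_i,\rho_i/2)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Set $g_i(t)=f_i\circ X_t^{-1}+\pi_i(t)+k_i$. Here $\pi_i(t)$ is the combination of four fixed bumps in the prescribed disc which keeps the moments constant. Define $\omega$ successively by adding $g_i(t_i)$ at time $t_i$. As long as $\omega$ is tame, $|\partial_t\pi_i|\la\rho_i^{-b}\|f_i\|_{L^\infty}$. Moreover $\omega$ is the transport of a tame partial sum, plus transported terms $\pi_i+k_i$, whose sum is tame because $I\le\rho_*^{3-b}$. So $\omega$ stays tame.

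Let $G(t)=\sum_{t_i>t}g_i(t)$. The path $\Omega=\omega+G$ is tame, has no jumps, and starts at $\omega^+$. By Lemma \ref{korn},
\[
\|G\|_w\la I,\qquad [\partial_tG]_w\la I\rho_*^{-b},\qquad |(\partial_t+u_\omega\cdot\nabla)G|\la I\rho_*^{-b}w\rho^{-3}
\]
between jumps. Put $\qq=\cQ G$ and $y=u_G-\qq V$. Then
\[
|y|\la I\rho_*^{-b}w\rho^{b-2},\qquad |u_G|\la r^{2-b}\rho^{-1}.
\]
For $\rho_*=\ur$ this is Lemma \ref{vel}. In the other case $G-\qq\psi$ is supported in $B(x_0,r/3)$ and annihilates all polynomials of degree at most two. Hence $|y|\la Ir^2d^{-4}$, and we use \eqref{elem}.

The path $\Omega$ satisfies the identities of Lemma \ref{glue} with
\[
H=(\partial_t+u_\omega\cdot\nabla)G+y\cdot\nabla\Omega,\qquad H'=\partial_tG+\cD\big(y\odot(u_\Omega+u_\omega)-\qq V\odot u_G\big).
\]
These terms vanish after $t_N$, and they obey the required bounds by \eqref{W1} and \eqref{W2}. Also $\int|\qq|\la Irt_N$, and $\int\qq$ differs from $\sum t_i\cQ g_i$ by $\la Irt_N^2\rho_*^{-b}$. We conclude by applying Lemma \ref{glue} on $[0,2T/3]$ and modifying $\Omega$.
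\end{proof}

\section{Building blocks}\label{build}
In this section the level and the frame are those of a cell jump, with cost $\Phi$ and duration $T$. Thus $\rho\approx r$ on $B(x_0,r/2)$. Set
\[
n=r/\ell_\eps\ge\eps^{-4\sigma/9},\qquad \tau=r\ell_\eps^{b-1}=\eps^\xi T,\qquad \theta=\tau r^{-b}\le n^{-1/2}.
\]
Note that $\eps\tau=r^3n^{-2}$ and $n^{-1/50}\le h^8$.

Let $P_a=|\cdot-a|^2$. If $\mu\in\cP^*$ and $\mu(P_a)=0$, then $\mu(P)=\gamma P(a)+m\cdot\nabla P(a)$ for some $\gamma\in\RR$ and $m\in\RR^2$. These are the moments of
\[
\mu_a:=(\gamma-m\cdot\nabla)\varphi_s(\cdot-a),
\]
where $s\approx hr$ is a radius attached to the point $a$. If $\gamma\neq0$, the set $\{X:\mu(P_X)=0\}$ is a circle through $a$ of radius $|m/\gamma|$.

We call $\mu_{a'}-\mu_a$ a \emph{transfer} if this circle lies in $B(x_0,0.31r)$, passes through $a'$, and
\[
|a-a'|\approx r,\qquad |m|\approx\eps .
\]
In that case $|\gamma|\approx\eps/r$.

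\begin{propos}[Building blocks]\label{flight}
Let $\omega^\pm$ be tame with zero mean, let $\omega^+-\omega^-$ be a transfer, and let $T'\le T$ with $T'\approx T$. There is an admissible broken solution on $[0,T']$ which jumps from $\omega^-$ at time zero, ends at $S_{T'}\omega^+$, and satisfies \eqref{Lq}. Its jumps are remainders of level at most $\eps^{1+\eta/2}$ and total cost at most $\eps^{\xi/6}\Phi$.
\end{propos}

\subsection{Construction of the principal block}
Near the origin write $K=K^\circ+K'$, where $K^\circ(x)=x^\perp/(2\pi|x|^2)$ and $K'$ is smooth and odd. By the symmetries of the square, $K'(x)\cdot x=O(|x|^4)$.

The Lamb--Chaplygin dipole (see \cite{MvH} or \cite[Section 2]{BCK}) is a Lipschitz function $Z$, supported in the closed unit disc and odd in $x_2$, such that
\[
(K^\circ*Z-e_1)\cdot\nabla Z=0,\qquad \int xZ\,dx=2\pi e_2 .
\]
Let $Z_m$ be the rotated positive multiple of $Z$ with $\int xZ_m=m$. We set
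\[
\zeta=\ell^{-3}Z_m\Big(\frac{x-X}\ell\Big)+\gamma\varphi_\ell(x-X),\qquad U=-\frac{m^\perp}{2\pi\ell^2}.
\]
The first term of $\zeta$ is a planar travelling wave with velocity $U$. The moments of $\zeta$ are $P\mapsto\gamma P(X)+m\cdot\nabla P(X)$.

Let $\bar\ell=\tau^{1/b}$, so that $\bar\ell\le\ur$ and $\bar\ell\le rn^{-1/3}$. The radius will be
\[
\ell(t)=\ell_\eps e^{\nu|t-t_*/2|},\qquad 0\le t\le t_*=2\nu^{-1}\log(\bar\ell/\ell_\eps).
\]
The solution $(X^0,m^0)$ of $\dot X=U$, $\dot m=-\gamma U$ with initial value $(a,m)$ runs along the circle and keeps the moments equal to $\mu$. We choose $\nu\approx1/\tau$ so that $X^0(t_*)=a'$ on the first passage. Then $t_*\la\tau$.

The rest of the fluid is transported by a smoothed version of the dipole. Let
\[
R=rn^{-12/25},\qquad \bar\zeta=\zeta*\varphi_R,\qquad z=u_{\zeta-\bar\zeta}.
\]
Since $\varphi$ is radial, $z$ is supported in $B(X,\ell+R)$, and $|z|\lesssim\eps(\ell+|x-X|)^{-2}$. Define $\varpi$ and $v=u_\varpi$ by
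\[
\partial_t\varpi+(v+u_{\bar\zeta})\cdot\nabla\varpi=0,\qquad \varpi(0)=\omega^--\mu_a .
\]
With $\tilde v=v+K'*\zeta$, put
\[
Y=\zeta\,(\tilde v-\tilde v(X))+(\varpi-\varpi(X))\,z,\qquad c=\frac m{|m|^2}\int Y\cdot(x-X)\,dx .
\]
We couple $\varpi$ to the equations
\begin{equation}\label{ode}
\dot X=U+\tilde v(X)+c,\qquad \dot m=-\gamma(U+c)+\int Y\,dx,
\end{equation}
with the same initial value as $(X^0,m^0)$.

To solve this system, consider continuous paths with $|X-X^0|\le R$ and $|m-m^0|\le|m^0|/2$. In $B(x_0,r/2)$ we have $\tau|\nabla^ku_{\bar\zeta}|\lesssim\eps\tau R^{-2-k}\le n^{-1/2}R^{1-k}$ for $k=0,1$. Outside this disc $|\nabla^ku_{\bar\zeta}|\le\rho^{1-b-k}$. Hence $\varpi$ stays tame, and
\begin{equation}\label{Yc}
\|Y\|_{L^1}\la\eps r^{-b},\qquad |c|\la r^{-b}(\ell+R^2/r)\lesssim\min\{r^{1-b},\ell/\tau\}.
\end{equation}
Freeze $\tilde v(X)$, $c$ and $Y$ in \eqref{ode}. The resulting system is linear, and its homogeneous part rotates $m$. Its solution therefore satisfies
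\begin{equation}\label{dev}
|m-m^0|\la\theta\eps,\qquad |X-X^0|\la\theta r\le h^8R .
\end{equation}
This defines a compact map of the set of paths into itself, which is continuous by the stability of Lipschitz Euler flows. Schauder's theorem gives a solution of \eqref{ode}.

\subsection{The error during the flight}
The path $\Omega=\varpi+\zeta$ solves \eqref{VOR} up to the error
\[
F=F_0+z\cdot\nabla\varpi,\qquad F_0=\partial_t\zeta+(u_\zeta+v)\cdot\nabla\zeta .
\]
For $P\in\cP$ the planar self-interaction $\int\zeta\,(K^\circ*\zeta)\cdot\nabla P$ vanishes. Thus
\begin{equation}\label{mom}
\int FP=\frac d{dt}\int\zeta P-\int\big(\zeta\,\tilde v(X)+Y\big)\cdot\nabla P .
\end{equation}
At a given time, test with $1$, $x-X$ and $|x-X|^2$. The equations \eqref{ode} and $U\cdot m=0$ show that $F$ is balanced.

The travelling wave equation cancels the leading part of $F_0$. Each remaining term is bounded by $\eps\ell^{-3}$ times one of the rates
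\[
|\dot m|/\eps,\qquad \nu,\qquad |c|/\ell,\qquad |\gamma|\ell^{-2},\qquad \sup_{B(X,\ell)}|\nabla\tilde v| .
\]
All of these are $\la1/\tau$. So $|F_0|\la\eps\tau^{-1}\ell^{-3}1_{B(X,\ell)}$. Note also that $\int F_0=0$.

Divide $[0,t_*]$ at times $t_j$ into steps of length $\tau_j\in[\frac12,1]\,\eps^\eta\ell_j^b$, where $\ell_j=\ell(t_j)$. During one step, $X$ and $\ell$ change by much less than $\ell_j$. On this step we use the frame
\[
\rho_j=\min\{\rho,\ \ell_j+|\cdot-X(t_j)|\},\qquad \text{center }X(t_j),\qquad r_j=\max\{\ell_j,\ rn^{-7/10}\}.
\]
Since $\eps\le\ell^{3-b}$, the path $\Omega$ is tame for $\rho_j$.

\begin{lemma}\label{res}
In this frame $\|F\|_w\la\eps/\tau$.
\end{lemma}
\begin{proof}
Let $R_j=\ell_j+R$. The weighted supremum of $F_0$ is $\la\eps/\tau$, and that of $z\cdot\nabla\varpi$ is $\la\eps r^{-1-b}R_j(R_j/r_j)^3$.

Given a test function $\phi$, take $P$ from Lemma \ref{korn} on $B(X(t_j),2r_j)$. There $|\nabla(\phi-P)|\la1$, so $|\int F_0(\phi-P)|\la\eps/\tau$. Compare $P$ with the polynomial given by the same lemma on $B(X(t_j),2R_j)$. Gradients of elements of $\cP$ are affine, so $|\nabla(\phi-P)|\la(R_j/r_j)^4$ on the larger disc. Finally, $z\cdot\nabla\varpi$ is the divergence of $(\varpi-\varpi(X))z$, whose $L^1$ norm is $\la\eps r^{-1-b}R_j$. As $F$ is balanced,
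\[
\|F\|_w\la\frac\eps\tau\Big(1+\theta\,\frac{R_j^5}{r\,r_j^4}\Big).
\]
The last summand is $\lesssim\theta$ if $\ell_j\ge R$. Otherwise it is $\lesssim n^{-1/2-12/5+14/5}\le1$.
\end{proof}

Lemma \ref{glue}, with $\qq=0$ and $J=\eps\tau_j/\tau$, now gives a broken solution equal to $\Omega$ at every $t_j$. It has two jumps of norm $\la\eps\tau_j/\tau$ in each step.

\subsection{Launch and landing}
Let $k(t)$ be $\mu_{a'}$ plus a combination of four fixed bumps in $B(a',hr)$, chosen so that $k(t)$ has the moments of $\zeta(t)$. Then $k(0)=\mu_{a'}$. By \eqref{mom} and \eqref{Yc},
\begin{equation}\label{kk}
|\partial_tk|\la\eps h^{-4}r^{-3-b},\qquad |k|+hr|\nabla k|\lesssim\eps(hr)^{-3}.
\end{equation}
Set $\tilde\Omega=\varpi+k$ on $[0,t_*]$, and continue it by the Euler flow. This path is tame for $\rho$, and $\tilde\Omega(0)=\omega^+$.

At time zero we jump from $\omega^-$ to $\Omega(0)$. At time $t_*$ we jump to $\tilde\Omega(t_*)$, absorbing in this jump the last one of the flight. Apart from the absorbed term, these two jumps are $\zeta(0)-\mu_a$ and $k(t_*)-\zeta(t_*)$.

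Both are balanced. By \eqref{dev} they are supported in discs of radius $\approx hr$. They have the form $f+\dv Y'$ with $hr\|f\|_{L^1}+\|Y'\|_{L^1}\lesssim\eps$. By Lemma \ref{korn}, they have norm $\la\eps$ in the frames of the first and last steps, with $r_j$ replaced by $Chr$.

\subsection{Correction of the background}
It remains to pass from $\tilde\Omega$ to $S_t\omega^+$. We use the frame $(\rho',x_0,r)$, where
\[
\rho'=\min\{\rho,\ rn^{-1/4}+\dist(\cdot,\{a,a'\})\}.
\]
The inequality \eqref{adm} and the first two inequalities in \eqref{cons} remain true for $\rho'$.

\begin{lemma}\label{back}
In this frame, $\tilde\Omega$ satisfies the hypotheses of Lemma \ref{glue} on $[0,2T'/3]$ with $J=\eps^{1+\xi}$.
\end{lemma}
\begin{proof}
For $t\le t_*$ put $\qq=\cQ(k-\bar\zeta)$ and $y=u_{k-\bar\zeta}-\qq V$. For $t>t_*$ put $\qq=0$. By \eqref{bil}, the identities of Lemma \ref{glue} hold with
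\begin{align*}
H&=y\cdot\nabla\varpi+\partial_tk+(u_{\tilde\Omega}-\qq V)\cdot\nabla k,\\
H'&=2\cD(y\odot v-\qq V\odot u_k)+H'',\qquad H''=\partial_tk+\dv(\bar\zeta v+ku_k).
\end{align*}
The function $k-\bar\zeta$ is balanced and supported in $B(x_0,r/3)$. It has the form $f+\dv Y'$ with $r\|f\|_{L^1}+\|Y'\|_{L^1}\lesssim\eps$. Thus $|\qq|\lesssim\eps r$, and both conditions on $\qq$ follow from $t_*\la\eps^\xi T$. Outside $B(x_0,r/2)$ we also get $|y|\lesssim\eps r^2d^{-4}$. By \eqref{elem} and \eqref{W1}, this region contributes $\la\theta\eps$ to the terms containing $y$.

Inside $B(x_0,r/2)$, \eqref{dev} gives $|y|\lesssim\eps(R+|x-X^0|)^{-2}+\eps(hr)^{-2}$. Let $d_*=R+\dist(x,\{a,a'\})$. We claim that
\begin{equation}\label{wake}
\int_0^{t_*}\sup_{B(x,R)}|y|\,dt\la\frac{\eps\tau}{Rd_*}.
\end{equation}
The times with $R+|x-X^0|\ge d_*/2$ contribute $\la\eps\tau/d_*^2$, and $(hr)^2\ge Rd_*$. At the other times $X^0$ is at distance at least $d_*/2$ from $a$ and $a'$. By the exponential law for $\ell$, its speed is then $\gtrsim d_*/\tau$. Integrating along the circle proves \eqref{wake}.

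In this disc, the trajectories of $u_{\tilde\Omega}-\qq V$ move by less than $R$ during the flight. We also have $|v|+r^2|\nabla\varpi|\la r^{1-b}$ and $d_*\lesssim\rho'\lesssim(r^2d_*)^{1/3}$. By \eqref{wake}, the terms containing $y$ contribute $\la\eps\theta r/R\le\eps h^8$ to both required bounds. By \eqref{kk}, the other terms of $H$ contribute $\la\eps\theta h^{-4}$. By \eqref{W2}, the term $\qq V\odot u_k$ contributes $\la\eps\theta$.

It remains to estimate $H''$. By \eqref{bil},
\[
F=2\cD(z\odot v)+\partial_t\zeta+\dv(\bar\zeta v+\zeta u_\zeta).
\]
Since $F$ is balanced, $\int H''P=\int(\zeta u_\zeta-ku_k)\cdot\nabla P$ for $P\in\cP$. This vanishes for affine $P$. For $P=P_{x_0}$ it is $O(\eps^2r^2)$, because $K(x)\cdot x=O(|x|^4)$. So $H''-\lambda\Delta\varphi_{r/3}(\cdot-x_0)$ is balanced for some $|\lambda|\lesssim\eps^2r^2$. On the torus, every test function in the definition of $[\cdot]_w$ satisfies $\|\Delta\phi\|_{L^2}\lesssim\|\cE\phi\|_{L^2}\la r^{-3}$. Together with Lemma \ref{korn} and $\|\bar\zeta\|_{L^1}\lesssim\eps/R$, this gives
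\[
[H'']_w\la\eps r^{-b}\big(h^{-4}+r/R\big)+\eps^2r^{-2}.
\]
The time integral is $\la\eps h^8$. All the contributions are therefore smaller than $\eps^{1+\xi}$.
\end{proof}

We reach $S_t\omega^+$ by two jumps of norm $\la\eps^{1+\xi}$, at the times $T'/3$ and $2T'/3$.

\subsection{Proof of Proposition \ref{flight}}
Suppose a jump has norm $\la J$ in a frame of radius $r'$, with $\eps^2\le J\le\eps$. It then satisfies the norm bound of a remainder of level $\eps'=\eps^{\eta/2}J$. Its cost $\Phi_1$ and duration $T_1$ satisfy
\begin{equation}\label{child}
\Phi_1\le\eps^{-9\eta}\Psi_{1/3}(J,r'),\qquad (\eps')^{-\eta}T_1\le\eps^{-9\eta}\Psi_\beta(J,r').
\end{equation}
We combine this with \eqref{Psi} and $h^{2\sigma/3}\le\eps^{6\xi}$.

\emph{Launch and landing.} Here $J=\eps$ and $r'\approx hr$. The right-hand sides of \eqref{child} are at most $\eps^{2\xi}\Phi$ and $\eps^\xi\tau$.

\emph{Steps of the flight.} Here $J=x\eps$, with $x=\tau_j/\tau\approx\eps^\eta(\ell_j/\ell_\eps)^b/n$. Since $b>3/2$,
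\[
x^{-2/3}r_j/r\lesssim\eps^{-\eta}n^{-1/30}\le h,\qquad r_j/r\le h .
\]
The right-hand sides of \eqref{child} are at most $\eps^{2\xi}\Phi\,\tau_j/\tau$ and $\eps^\xi\tau_j$.

\emph{The last two jumps.} Here $J=\eps^{1+\xi}$ and $r'=r$. The right-hand sides are at most $\eps^{\xi/5}\Phi$ and $\eps^{\xi/5}T$.

In each case \eqref{adm} holds, and the window ends before the next jump or before $T'$. Since $\sum\tau_j\la\tau$, the total cost is at most $\eps^{\xi/6}\Phi$.

For \eqref{Lq} we use $\|\rho^{-3}\|_{L^q}\la\ur^{\,2/q-3}$, which holds for every weight. The dipole and the gluing errors of the flight have $L^q$ norm $\lesssim\eps\ell^{2/q-3}$. They satisfy \eqref{Lq} with $\Theta=\ell_\eps/\ell(t)$ on $[0,t_*]$, because
\[
\int_0^{t_*}\Theta\le2/\nu\approx\tau=\ell_\eps^{4b/3-2}\Phi .
\]
No power of $L$ is lost here.

By \eqref{cons}, the constant $\Theta=\eps^\xi$ is also allowed in \eqref{Lq}. It covers every function bounded by
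\begin{equation}\label{negl}
\eps^{1-2\eta}\rho^{-3},\qquad \eps^{1-2\eta}(\rho')^{-3},\qquad\text{or}\qquad \eps h^{-5}r^{-3}1_{B(x_0,r)} .
\end{equation}
This includes $k$ and $\tilde\Omega-S_t\omega^+$, which are the remaining terms. \qed

\section{Definition of the perturbations}\label{pert}
We now construct the broken solution of Proposition \ref{iter}.

\subsection{Remainders}\label{rem}
By \eqref{cons}, Lemma \ref{atoms} applies with $J=\eps^{1-\eta}$. Write $w_i=w(x_i)$ and
\[
\eps_i=\min\{\eps w_i/M,\ \rho_i^{3/2-\sigma}\}.
\]
Divide $g_i$ into $N_i\approx\eps^{1-\eta}w_i/\eps_i$ equal parts, each bounded by $\frac12\eps_i\rho_i^{-3}$. Since $\rho_i\le d(x_i)$, \eqref{Psi} gives
\begin{equation}\label{sum}
\sum_iN_i\eps_i^\alpha\rho_i\lesssim\eps^{-\eta}\sum_i\Psi_\alpha(\eps w_i,\rho_i)\la\eps^{-\eta}\Psi_\alpha(\eps,r),\qquad \alpha\in\{\tfrac13,\beta\}.
\end{equation}
We give the parts consecutive windows of lengths $\eps_i^\beta\rho_i$. By \eqref{sum}, the last window ends at a time $\la\eps^{2\eta}T$. We apply Lemma \ref{split} to these parts, with $k_i=0$, $\rho_*=\ur$, $I\la\eps^{1-\eta}$ and $J=\eps^{1+\eta}$.

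\subsection{Cell jumps}\label{cell}
We use the notation of Section \ref{build}.

\begin{lemma}\label{comb}
Let $g=\sum_j\gamma_j\varphi_{s_j}(\cdot-a_j)$ be balanced, with $\lesssim1$ terms, $a_j\in Q$, $s_j\approx hr$ and $|\gamma_j|\lesssim\eps/r$. Then $g$ is a sum of transfers, whose number depends only on the number of terms.
\end{lemma}
\begin{proof}
Let $a_\pm=x_0\pm\frac r{10}e_1$. The polynomials $P_{a_j},P_{a_+},P_{a_-}$ are linearly independent, uniformly after rescaling. So we can write $\gamma_j\delta_{a_j}=\mu^{j,+}+\mu^{j,-}$ in $\cP^*$, with terms of comparable size, where $\mu^{j,\pm}$ vanishes on $P_{a_j}$ and $P_{a_\pm}$. Since $g$ is balanced, $\mu:=\sum_j\mu^{j,+}=-\sum_j\mu^{j,-}$. Therefore
\[
g=\sum_{j,\pm}\big(\mu^{j,\pm}_{a_j}-\mu^{j,\pm}_{a_\pm}\big)+\big(\mu_{a_+}-\mu_{a_-}\big).
\]
Each summand has the form $\mu_{a'}-\mu_a$. It depends linearly on its vector $m$, which is $O(\eps)$, because $\gamma=2m\cdot(a'-a)/|a'-a|^2$.

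Write $m=(m+m_0)-m_0$, with $m_0$ parallel to $a'-a$ and $10|m|\le|m_0|\approx\eps$. The two corresponding circles have radius at most $0.51|a-a'|$ and pass through $a_+$ or $a_-$. So they define transfers.
\end{proof}

Divide $Q$ into $M^2$ equal squares. Let $\chi_j$ be a partition of unity on $Q$, supported in their $hr$-neighborhoods, with $|\nabla\chi_j|\lesssim(hr)^{-1}$. Set
\[
r'=r/M+40hr,\qquad \eps'=(1+h)(r'/r)^3\eps .
\]
Let $Q_j$ be the concentric squares of side $r'/10$, and $\Pi_j$ their operators at level $\eps'$. Then
\[
g=\sum_j\big(\chi_jf-\Pi_j(\chi_jf)\big)+\Big(\sum_j\Pi_j(\chi_jf)-\Pi f\Big).
\]
By Lemma \ref{comb}, the last bracket is a sum of transfers.

We give the first $M^2$ pieces windows of length $(\eps')^\beta r'$ inside $(0,T/8)$. This is possible because $\beta>1/3$ and $M$ is large. We give the transfers disjoint slots of length $\approx T$ in $(T/8,3T/16)$, and reserve $\lesssim1$ further slots there. The pieces chosen so far satisfy $|\sum t_i\cQ g_i|\lesssim\eps rT$.

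We cancel this sum by further transfers. Place bumps $\varphi_{hr}$ at the points $x_0+\frac r{40}e^{ij\pi/4}$, $0\le j\le7$, with coefficients $\operatorname{Re}(\lambda e^{-ij\pi/2})$. Their sum $g_0$ is balanced. For a suitable $|\lambda|\lesssim\eps/r$ we have
\[
\frac T{16}\,\cQ g_0=\sum t_i\cQ g_i .
\]
Decompose $g_0$ into transfers and put them in the reserved slots. Put their negatives, which are also transfers, in the same slots delayed by $T/16$. The enlarged family still sums to $g$, and now $\sum t_i\cQ g_i=0$.

Apply Lemma \ref{split} with $\rho_*=r$. The terms $f_i$ are the functions $\chi_jf$, and all the bumps are counted in the terms $k_i$. We have $I\lesssim\eps h^{-4}$ and $Tr^{-b}\le h^{100}$, so we may take $J=\eps^{1+\xi}$. Finally, we replace each transfer, within its slot, by the broken solution of Proposition \ref{flight}.

\section{New error}\label{err}

\subsection{Jumps produced by a remainder}
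In Section \ref{rem}, points move by much less than $\rho$, and $|\pi_i|\le\|f_i\|_{L^\infty}$. So each part produces a balanced jump, bounded by $\eps_i\rho_i^{-3}$ and supported in the square of side $\rho_i/10$ centered at $x_i$. The operator $\Pi$ vanishes on it. Hence it is a cell jump of level $\eps_i\le\eps/M$ in the frame $(\rho,x_i,\rho_i)$. Condition \eqref{adm} follows from
\[
\eps_i^{\beta-\eta}\rho_i\le\eps^{\beta-\eta}r\le\ur^{\,b}.
\]
By \eqref{sum}, these jumps have total cost $\la\eps^{2\eta}\Phi$.

The last two jumps are remainders of level $\eps^{1+\eta}$ in the original frame. By \eqref{Psi}, their costs and durations are at most $\eps^{\eta/4}\Phi$ and $\eps^{\eta/4}T$. So they are admissible and their windows fit. The total cost is less than $\Phi$.

By Lemma \ref{split}(iii), $|\omega(t)-S_t\omega^+|\le\eps^{1-2\eta}\rho^{-3}$. Together with \eqref{cons}, this gives \eqref{Lq} with $\Theta=\eps^\xi$.

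\subsection{Jumps produced by a cell jump}
In Section \ref{cell}, points near $Q$ move by less than $hr$, and $|\pi_j|\le h\eps r^{-3}$. Thus $f_j'=(\chi_jf)\circ X_{t_j}^{-1}+\pi_j$ is supported in $Q_j$, is bounded by $\eps'(r')^{-3}$, and has the moments of $\chi_jf$. The corresponding jump is $f_j'-\Pi_jf_j'$.

Let $x_j$ be the center of $Q_j$, and use the weight $\min\{\rho,r'+|\cdot-x_j|\}$. We have $\eps'\le\eps/M$ and $\eps'\le(r')^{3/2-\sigma}$. These inequalities and \eqref{adm} give $(\eps')^{\beta-\eta}r'\le\min\{\ur,r'\}^b$. So we obtain $M^2$ admissible cell jumps, with total cost
\[
M^2(\eps')^{1/3}r'=(1+h)^{1/3}(1+40Mh)^2\,\Phi .
\]
Each of the $\lesssim1$ transfers contributes at most $\eps^{\xi/6}\Phi$. By \eqref{child}, the last two jumps are admissible remainders with cost at most $\eps^{\xi/5}\Phi$ and duration at most $\eps^{\xi/5}T$. The total cost is therefore at most $(1+\eps^\eta)\Phi$.

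The difference in Lemma \ref{split}(iii) is covered by \eqref{negl}, and the flights satisfy \eqref{Lq} by Proposition \ref{flight}. This completes the proof of Proposition \ref{iter}, and hence of Theorem \ref{main}. \qed

\end{document}
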